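\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rH}{\tilde H}

\title{The Cohomological Width of Random Clique Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the integral homology of the random clique complex $X(n,p)$ in all dimensions at once, for every density $1/n\le p\le p_0<1$. A.a.s.\ the $d$-th homology vanishes unless $np^d>(\ln n)^{-O(1)}$ and $np^{d+1}<(\ln n)^6$, and the length of this window has the right order. It follows that the homotopy type undergoes a phase transition when $1/p$ is polylogarithmic. At lower densities the complex is a wedge of spheres outside narrow transitional ranges, even when its dimension grows with $n$. All Steenrod operations act non-trivially if and only if $p=(\ln n)^{-o(1)}$. The clique complex of almost every graph has $\Theta(\log\log n)$ non-zero homology groups, and its largest non-zero Steenrod square has degree $\Theta(\log\log n)$.
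\end{abstract}

\section{Introduction}
\subsection{Background}
The \textbf{lower multiparametric model} \cite{CF} builds a random complex on $[n]$ one dimension at a time: an $i$-simplex whose boundary is present is added with probability $p_i$. For $p_i=n^{-\alpha_i}$, Fowler \cite{Fow} located its rational cohomology. Kogan \cite{Kog24} studied the structure this cohomology carries. He showed that rational cup products vanish for generic positive exponents. He also showed that each non-zero Steenrod operation acts non-trivially for an open set of exponents, which depends on the operation. He left open the cases where some $\alpha_i$ are zero, or where some $p_i$ decay more slowly than any power of $n$.

These cases include the \textbf{random clique complex} $X=X(n,p)$, given by $p_1=p$ and $p_2=p_3=\dots=1$. Its faces are the cliques of $G(n,p)$, and $X(n,1/2)$ is the uniformly random flag complex on $[n]$. In a fixed dimension the basic picture is due to Kahle \cite{Kah09,Kah14}. We write ``a.a.s.'' for ``with probability tending to $1$''.

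\begin{theorem}[Kahle]
Fix $d\ge1$ and let $p=n^{-\alpha}$. Then a.a.s.:
\begin{itemize}
\item $H_d(X;\Z)=0$ if $\alpha>1/d$ or $\alpha<1/(2d+1)$;
\item $H_d(X;\Q)=0$ if $\alpha<1/(d+1)$;
\item $H_d(X;\Q)\ne0$ if $1/(d+1)<\alpha<1/d$.
\end{itemize}
\end{theorem}

Kahle conjectured that in the last range $X$ is a wedge of $d$-spheres when $d\ge3$. Related results in fixed dimension concern $H_1$ with $\Z/2$ coefficients \cite{DHK}, collapsibility \cite{Mal,Kog26}, and the homology of induced subcomplexes \cite{DN}. When every $p_i$ is bounded away from $0$ and $1$, which excludes clique complexes, Barmak and Farber \cite{BF} proved that the lower model is a suspension.

Much less has been published about clique complexes of growing dimension. For $p=1/2$, Meshulam's common neighbor criterion \cite{Mes} and the clique number confine the homology only to dimensions between about $\frac12\log_2n$ and $2\log_2n$. We determine, up to a constant factor, how many dimensions it occupies at every density. This decides how far the wedge of spheres picture extends, and when Steenrod operations appear.

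\subsection{Results}
Fix $p_0<1$. Throughout, $1/n\le p=p(n)\le p_0$, constants depend only on $p_0$, and $n$ is large.

\begin{definition}
Put $\ell=\ln n$ and $\lambda=\ln(1/p)$. The \textbf{center} and the \textbf{width} of $X(n,p)$ are
\[\kappa=\frac{\ln n}{\ln(1/p)},\qquad w=\frac{\ln\ln n}{\ln(1/p)}.\]
Thus $p^{-\kappa}=n$ and $p^{-w}=\ell$.
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{window}
There is a constant $A\ge6$ such that a.a.s.\ the following hold for all $d$.
\begin{enumerate}
\item If $np^{d+1}\ge\ell^6$, then $\rH_d(X;\Z)=0$.
\item If $np^d\le\ell^{-A}$, then $\rH_d$ vanishes for every induced subcomplex of $X$, over every field and hence over $\Z$.
\end{enumerate}
In particular, the reduced homology of $X$ lies in the window $\kappa-1-6w<d<\kappa+Aw$.
\end{theorem}

The window cannot be shortened by more than a constant factor, because a fixed proportion of it carries arbitrary homology.

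\begin{theorem}\label{summands}
Suppose $w\ge10$. Then a.a.s., for every non-empty flag complex $K$ with at most $w/10$ vertices and every integer $j\in[\kappa-0.9w,\kappa-0.6w]$, a wedge of at least $n^{w/200}$ copies of $\Sigma^jK$ is, up to homotopy, a wedge summand of $X$.
\end{theorem}

Together they give the phase transition.

\begin{theorem}\label{phase}
There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item If $\kappa\ge3$ and $\operatorname{dist}(\kappa,\Z)\ge Aw$, then $X$ is a.a.s.\ homotopy equivalent to a wedge of $\lfloor\kappa\rfloor$-spheres.
\item If $w\ge C$, then a.a.s.\ $X$ is not a wedge of spheres, and:
\begin{itemize}
\item between $cw$ and $Cw$ of the groups $\rH_d(X;\Z)$ are non-zero;
\item for each $2\le m\le e^{cw}$, at least $cw$ of them have a direct summand $\Z/m$;
\item $Sq^i$ acts non-trivially for all $i\le cw$, and every Steenrod operation of degree at least $Cw$ acts trivially.
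\end{itemize}
\item The following are equivalent:
\begin{itemize}
\item[(a)] $w\to\infty$, that is, $p=(\ln n)^{-o(1)}$;
\item[(b)] for each finite complex $K$, a.a.s.\ some suspension of $K$ is a wedge summand of $X$;
\item[(c)] each non-zero element of each mod $q$ Steenrod algebra a.a.s.\ acts non-trivially on $\rH^*(X;\Z/q)$.
\end{itemize}
\item If $p\ge n^{-1/4}$, then $X$ is a.a.s.\ homotopy equivalent to a suspension, so its cup products vanish over every ring.
\end{enumerate}
\end{theorem}

For $p=n^{-\alpha}$, part (1) is the statement conjectured by Kahle. The theorem shows that this behavior persists as long as $w\to0$, and that it fails at every density with $w\ge C$.

\begin{example}
For $p=1/2$, the homology lies in dimensions $\log_2n+O(\log\log n)$ and occupies $\Theta(\log\log n)$ of them. By Hochster's formula, Theorems \ref{window} and \ref{summands} also show that the edge ideal of almost every graph has regularity $\log_2n+O(\log\log n)$ over every field.
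\end{example}

The difficulty in Theorem \ref{window} is that an induction on links may have about $\ln n$ steps, so it cannot lose even a constant factor at each step. For part (1) we pass to multipartite complexes and allow one class to be smaller than the others. That hypothesis reproduces itself with no loss. To get from fields to $\Z$ we use two rounds of exposure, as Hoffman, Kahle and Paquette \cite{HKP} did for Linial--Meshulam complexes.

For part (2), counting the edges of a minimal cycle as in \cite{Kah09,Mal} is not enough, since there are too many graphs to sum over. We show instead that a cycle forces a large, almost complete subgraph. One step, passing repeatedly to the link of a vertex of low degree, is in the spirit of Kleitman and Winston \cite{KW}.

Theorem \ref{summands} combines two earlier ideas: Kahle's cross-polytope with a facet that has no common neighbor \cite{Kah09}, and Kogan's use of repeated suspension to make a given complex appear \cite{Kog24}.

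\subsection{Structure of the paper}
Section \ref{prelim} collects standard facts and the properties of minimal cycles. Section \ref{below} proves Theorem \ref{window}(1). Part (2) needs different arguments for small and large $p$, which are given in Sections \ref{small} and \ref{large}. Section \ref{steen} proves Theorems \ref{summands} and \ref{phase}, and Section \ref{open} lists open problems.

\section{Preliminaries}\label{prelim}
\subsection{Topology \& Probability}
We write $X[W]$ for the subcomplex induced on $W$, and $N(\tau)$ for the set of common neighbors of a vertex set $\tau$, with $N(\emptyset)=[n]$. Chain complexes are augmented, so $\rH_{-1}(\emptyset)\neq0$, and $Z_d$ denotes the $d$-cycles. A complex is \textbf{acyclic below $r$} if its reduced integral homology vanishes in all degrees $d<r$. The same then holds over every field. We use the following facts.

\begin{itemize}
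\item[(F1)] If $Y^+$ is obtained from $Y$ by adding a vertex with link $L$, then $H_d(Y^+,Y)\cong\rH_{d-1}(L)$. If it is obtained by adding an edge with link $L$, then $H_d(Y^+,Y)\cong\rH_{d-2}(L)$.
\item[(F2)] If $np^3-3\ln n\to\infty$, then $X$ is a.a.s.\ simply connected \cite{Kah09}.
\item[(F3)] Let $Y$ be a finite simply connected complex whose reduced homology lies in degrees $[a,a']$, with $a\ge2$ and $H_{a'}(Y)$ free. Then $Y$ is homotopy equivalent to a complex with one vertex and all other cells of dimension in $[a,a']$ \cite[Prop.~4C.1]{Hat}. If $a'\le2a-1$, such a complex is homotopy equivalent to a suspension (see \cite[Section 4]{BF}).
\item[(F4)] $P(\mathrm{Bin}(u,q)\ge m)\le\binom umq^m\le(uq)^m$. For $0<M\le u$, a set of size at most $u$ has at most $(eu/M)^M$ subsets of size at most $M$.
\end{itemize}

\subsection{General Results on Clique Complexes}
\begin{definition}
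Fix a graph and a field $\F$. The \textbf{rank} of a vertex set $W$ is the largest $k$ such that $\rH_{k-1}(X[W'];\F)\ne0$ for some $W'\subset W$. A set is \textbf{$k$-critical} if it is minimal among the sets of rank at least $k$. The only $0$-critical set is $\emptyset$.
\end{definition}

Parts (1) and (2) of the next lemma are essentially in \cite{Kah09}.

\begin{lemma}\label{crit}
Let $W$ be $k$-critical with $k\ge1$, and write $|W|=2k+t$.
\begin{enumerate}
\item $\rH_{k-1}(X[W];\F)\neq0$. Every $x\in W$ has a non-neighbor in $W$, and $W\cap N(x)$ has rank $k-1$.
\item $t\ge0$. Every $x\in W$ has at least $2k-2$ neighbors in $W$, and so at most $t+1$ non-neighbors.
\item If every vertex has at most $D$ non-neighbors in $W$, then $W$ spans at most $k+3tD$ non-edges.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, there is $d\ge k-1$ with $\rH_d(X[W])\ne0$ and $\rH_d(X[W\setminus x])=0$ for all $x$. By (F1), $\rH_{d-1}(X[W\cap N(x)])\ne0$, and minimality forces $d=k-1$. Since $X[W]$ is not a cone, $x$ has a non-neighbor. This proves (1), and (2) follows by induction.

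For (3), we may assume that some vertex $x$ has exactly $D$ non-neighbors. Take a $(k-1)$-critical $W'\subset W\cap N(x)$ and put $r=|W\setminus W'|\ge D+1$. Then $|W'|=2(k-1)+t-(r-2)$. If $r=2$, then $D=1$ and exactly one non-edge meets $W\setminus W'$. If $r\ge3$, at most $rD\le3(r-2)D$ non-edges do. Now apply induction to $W'$.
\end{proof}

To \textbf{link at $x$} is to replace a $k$-critical set $W\ni x$ by a $(k-1)$-critical subset of $W\cap N(x)$. The random events in Sections \ref{small} and \ref{large} concern only the graph, so their conclusions hold for all fields simultaneously.

\section{Vanishing Below the Window}\label{below}
Let $R$ be the largest integer with $np^R\ge\ell^6$. We must show that $X$ is a.a.s.\ acyclic below $R$, and we may assume $R\ge1$. Note that $R=O(\ell)$. Put
\[\Lambda=\ell^3,\qquad\eta_r=n^{2r+2}e^{-\Lambda/12}.\]

\begin{definition}
A \textbf{partitioned model} consists of at most $n$ vertices divided into classes, and a set of allowed pairs containing all pairs from different classes. Each vertex is \textbf{active} with a prescribed probability, and each allowed pair is an edge with probability $p$, all independently. Its complex is the clique complex on the active vertices. A class $V$ whose vertices share the activation probability $\pi$ has \textbf{weight} $\pi|V|$.
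\end{definition}

\begin{lemma}\label{base}
Let $T$ be the clique complex of an $r$-partite graph, and let $S$ be one of its parts. For $B\subset S$, let $T\langle B\rangle$ be obtained by deleting $S\setminus B$. If $T\langle B\rangle$ is acyclic below $r-1$, then over any field
\[Z_{r-1}(T)=\sum_{u\in S}Z_{r-1}(T\langle B\cup u\rangle).\]
\end{lemma}
\begin{proof}
Each $(r-1)$-face has exactly one vertex in $S$. So a cycle has the form $z=\sum_{u\in S}u*c_u$, where $c_u$ is an $(r-2)$-cycle avoiding $S$. Write $c_u=\partial f_u$ with $f_u$ in $T\langle B\rangle$. Then $u*c_u-f_u$ is a cycle in $T\langle B\cup u\rangle$. Subtracting these from $z$ for all $u\notin B$ leaves a cycle in $T\langle B\rangle$.
\end{proof}

\begin{proposition}\label{partite}
Let $0\le r\le R$. Consider a partitioned model with classes $V_0,\dots,V_r$ of weights $\mu_0,\dots,\mu_r$, in which no pair inside a class is allowed. Suppose that
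\[\mu_0p^r\ge\Lambda,\qquad\mu_kp^r\ge2R\Lambda\quad(1\le k\le r).\]
Then its complex is acyclic below $r$ with probability at least $1-\eta_r$.
\end{proposition}
\begin{proof}
We use induction on $r$. For $r=0$, the complex is empty with probability at most $e^{-\Lambda}$. Let $r\ge1$.

Let $Y$ be the complex on the active vertices of $V_1\cup\dots\cup V_r$. For $u\in V_0$, let $L_u\subset Y$ be induced on the neighbors of $u$. By induction, $Y$ and all the $L_u$ are acyclic below $r-1$, except with probability $(1+n)\eta_{r-1}$. For $S\subset V_0$, let $Y_S$ be $Y$ with a cone added over $L_u$ for each active $u\in S$. On the event just described, (F1) shows that $Y_S$ is acyclic below $r-1$ and that $\rH_{r-1}(Y_S;\F)$ equals
\[Q_\F(S):=Z_{r-1}(Y;\F)\Big/\sum_{u\in S\text{ active}}Z_{r-1}(L_u;\F).\]

\emph{The effect of one cone.} Given $Y$, generate a random vertex subset of density $p$ as the union of independent random sets $B$ and $B'$. Here $B$ has density $p/(2R)$, so $B'$ has density $p'\ge(1-\frac1{2R})p$. Let $T_k$ be obtained from $Y$ by restricting the classes $V_1,\dots,V_k$ to $B\cup B'$. Thus $T_0=Y$, and $T_r$ is distributed as $L_u$.

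Consider $T_{k-1}\langle B\cap V_k\rangle$. It comes from a model with $r$ classes, in which $V_k$ has weight $\mu_kp/(2R)$ and each other $V_i$ has weight at least $\mu_ip$. This model satisfies the hypothesis for $r-1$, with $V_k$ as the small class. Call $Y$ \emph{good} if, for each $k$, the conditional probability given $Y$ that this complex is not acyclic below $r-1$ is at most $p^r/(4r)$. Since $p^{-r}\le n/\Lambda$, Markov's inequality shows that $Y$ is good except with probability $4r^2p^{-r}\eta_{r-1}\le n\eta_{r-1}$.

Fix a good $Y$, a field $\F$, and a quotient $Q$ of $Z_{r-1}(Y;\F)$. Let $D_k$ be the dimension of the image of $Z_{r-1}(T_k)$ in $Q$. Condition on $T_{k-1}$ and $B\cap V_k$. If Lemma \ref{base} applies, the image of $Z_{r-1}(T_{k-1})$ has a basis each of whose elements comes from $T_{k-1}\langle(B\cap V_k)\cup u\rangle$ for a single vertex $u$. That element lies in the image of $Z_{r-1}(T_k)$ whenever $u\in B'$. Hence
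\[\E D_k\ge p'\,\E D_{k-1}-\frac{p^r}{4r}\dim Q.\]
Since $(p')^r\ge p^r/2$, we get $\E D_r\ge\frac14p^r\dim Q$.

\emph{The effect of many cones.} Split $V_0$ into sets $S_1,S_2$, each of size at least $|V_0|/3$. Expose the vertices of $S_i$ one at a time, applying the last bound to the current quotient. For good $Y$ and any fixed field,
\[P\big(Q_\F(S_i)\ne0\mid Y\big)\le n^r\exp(-\mu_0p^r/12)\le n^re^{-\Lambda/12}.\]
Use this first for $S_1$ and $\F=\Q$. By Hadamard's inequality, the torsion of $\rH_{r-1}(Y_{S_1};\Z)$ has order at most $(r+1)^{n^r/2}$, so it has at most $n^{r+1}$ prime divisors. Given $Y$, these primes are independent of the data attached to $S_2$. Use the bound for $S_2$ and $\F=\Z/q$, for each such prime $q$.

If none of these events fails, then $Q_{\Z/q}(V_0)=0$ for every prime $q$, so $\rH_{r-1}(Y_{V_0};\Z)=0$. The total failure probability is at most
\[(1+2n)\eta_{r-1}+(1+n^{r+1})n^re^{-\Lambda/12}\le\eta_r.\qedhere\]
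\end{proof}

\begin{proposition}\label{general}
Let $0\le r\le R$. If a partitioned model has $r+1$ classes of weight at least $2R\Lambda p^{-r}$, then its complex is acyclic below $r$ with probability at least $1-2\eta_r$.
\end{proposition}
\begin{proof}
The case $r=0$ is as before. For $r\ge1$, start from the $r+1$ given classes with no pairs inside them, and apply Proposition \ref{partite}.

Add the remaining vertices one at a time, with their edges to earlier vertices in other classes. The link of each new vertex comes from a partitioned model in which the weights of the given classes are multiplied by $p$. So it satisfies the hypothesis for $r-1$.

Then add the allowed pairs inside classes one at a time. The link of such a pair comes from a partitioned model in which at least $r$ of the given classes have their weights multiplied by $p^2$. So it satisfies the hypothesis for $r-2$. (Being acyclic below $-1$ is no condition.)

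If the vertex links are acyclic below $r-1$ and the pair links are acyclic below $r-2$, then by (F1) no step creates homology in a degree less than $r$. By induction, the failure probability is at most $\eta_r+2n\eta_{r-1}+2n^2\eta_{r-2}\le2\eta_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}(1)]
Divide $[n]$ into $R+1$ classes of size at least $n/(2R+2)$, with all vertices active and all pairs allowed. Since $\ell^6/(2R+2)\ge2R\Lambda$, Proposition \ref{general} applies with $r=R$. Finally, $\eta_R=e^{O(\ell^2)-\ell^3/12}\to0$.
\end{proof}

\section{Vanishing Above the Window for Small $p$}\label{small}
\begin{proposition}\label{propsmall}
There is an absolute constant $b\ge3$ with the following property. Let $p\le\ell^{-b}$, and let $j$ be the least integer with $L:=np^{j-1}\le\ell^{-b}$. Then a.a.s.\ there is no $j$-critical set.
\end{proposition}

Note that $2\le j\le\ell$ and $j\lambda=O(\ell)$. In this section a \textbf{facet} is a clique of size $j$, and a \textbf{ridge} is a clique of size $j-1$. The first step is to order a critical set so that it has a short description.

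\begin{definition}
Let $U\subset W$. An \textbf{excursion} from $U$ is a sequence of distinct vertices $y_1,\dots,y_a\in W\setminus U$ with the following property. Put $U_i=U\cup\{y_1,\dots,y_i\}$. Then each $y_i$ is adjacent to all of some ridge in $U_{i-1}$, and for $i\ge2$ this ridge contains $y_{i-1}$.
\end{definition}

\begin{lemma}\label{excursion}
Let $W$ be $j$-critical, and let $z$ be a non-bounding $(j-1)$-cycle of $X[W]$ with as few facets as possible. Let $U\subsetneq W$ contain a facet of $z$. Then there is an excursion from $U$ whose last vertex $y_a$ has at least $2j-2$ neighbors in $U_{a-1}$.
\end{lemma}
\begin{proof}
Suppose not. An \emph{exit} of an excursion of length $a\ge0$ is a facet $\rho\cup y$ with $\rho\subset U_a$ and $y\in W\setminus U_a$, where we also require $y_a\in\rho$ if $a\ge1$.

We claim that, for every excursion, every $(j-1)$-cycle $c$ of $X[W]$ is homologous to a cycle $c'$ such that
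\begin{itemize}
\item[(i)] each facet of $c'$ not contained in $U_a$ is a facet of $c$;
\item[(ii)] no facet of $c'$ is an exit.
\end{itemize}
We use downward induction on $a$. The claim is trivial when $U_a=W$. In general, choose $c'$ satisfying (i) with the fewest facets not contained in $U_a$. Suppose it has an exit $\rho\cup y$. Extend the excursion by $y_{a+1}=y$, and apply the induction hypothesis to $c'$, obtaining $c''$.

Let $y*g$ be the part of $c''$ on facets that contain $y$ and lie in $U_{a+1}$. Since $c''$ has no exits for the longer excursion, $g$ is a $(j-2)$-cycle. It lies in $U_a\cap N(y)$, which has fewer than $2j-2$ vertices. By Lemma \ref{crit}(2), $g=\partial f$ for a chain $f$ on that set. Then $c''-y*g+f$ is homologous to $c''$. Its facets not contained in $U_a$ are facets of $c'$, and $\rho\cup y$ is not among them. This contradicts the choice of $c'$ and proves the claim.

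Apply the claim to $z$ and the empty excursion. By (ii), the facets of $z'$ inside $U$ form a cycle, and so do the others. The first cycle bounds because $W$ is critical. By (i), the second has fewer facets than $z$, so it bounds too. Hence $z$ bounds, a contradiction.
\end{proof}

The \textbf{excess} of an ordering of a vertex set is $\sum_y\max(0,\deg^-(y)-(j-1))$, where $\deg^-(y)$ is the number of earlier neighbors of $y$.

\begin{lemma}\label{excess}
If $b$ is large, then a.a.s.\ every $j$-critical set has at most $\ell^3$ vertices and has an ordering of excess at most $0.6j^2$.
\end{lemma}
\begin{proof}
Start with a facet of $z$, and add excursions given by Lemma \ref{excursion} until $W$ is exhausted. This gives an ordering $x_1,x_2,\dots$ of $W$. For $i\ge j$, let $N_i$ be the set of earlier neighbors of $x_i$, and write $|N_i|=j-1+s_i$, where $s_i\ge0$. For $i>j$, either $s_{i-1}\ge j-1$, or $N_i$ contains $j-1$ elements of $N_{i-1}\cup\{x_{i-1}\}$.

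We count such ordered configurations of length $m\le\ell^3$ and excess $s=\sum s_i$. There are at most $2^{m+s}$ sequences $(s_i)$. Given the sequence and $N_{i-1}$, in either case there are at most $m^{s_{i-1}+1}m^{s_i}$ choices of $N_i$. The configuration has $(j-1)m-\binom j2+s$ edges. So the expected number in $G(n,p)$ is at most
\[p^{-\binom j2}(2\ell^3L)^m(2\ell^6p)^s\le p^{-j^2/2}\,2^{-m}p^{0.9s}.\]
The sum of this over $m=\lfloor\ell^3\rfloor$ and all $s$ tends to $0$, since $j^2\lambda=O(\ell^2)$. The sum over all $m$ and all $s>0.6j^2$ is $O(p^{0.04j^2})=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsmall}]
Let $\eta>0$ be a small absolute constant, and take $b$ large in terms of $\eta$. The implied constants in this proof are absolute. Assume the conclusion of Lemma \ref{excess}.

A $j$-critical set with $v$ vertices spans at least $(j-1)v$ edges. If $j<3/\eta$, the expected number of sets of size $v\le\ell^3$ with this many edges is at most $\sum_v(L\ell^{6j})^v=o(1)$. So assume $j\ge3/\eta$.

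We have $\ell^6p\le p^{1/(1+\eta)}$ and $\sum_v(np^j)^v=o(1)$. So a union bound shows that a.a.s.
\begin{equation}\label{sparse}
\text{every set of size $v\le\ell^3$ spans at most $(1+\eta)jv$ edges.}
\end{equation}
Let $W$ be $j$-critical and $x\in W$. Link at $x$, and then at a vertex of minimum degree in the resulting set. By (\ref{sparse}), we obtain a $(j-2)$-critical set $Q_x\subset W\cap N(x)$ with $2j-4\le|Q_x|\le2(1+\eta)j$. By Lemma \ref{crit}(2), each of its vertices has at most $4\eta j$ non-neighbors in it.

Let $x,y\in W$ and write $|Q_x\cap Q_y|=\theta j$. The union $Q_x\cup Q_y$ has $(4-\theta+O(\eta))j$ vertices and at least $(4-\theta^2/2-O(\eta))j^2$ edges. By (\ref{sparse}), $\theta(2-\theta)\le O(\eta)$. So $\theta$ is within $O(\eta)$ of $0$ or of $2$.

In the first case, consider the disjoint sets $Q_x$ and $Q_y\setminus Q_x$. In any ordering of $W$, the $i$-th vertex of either set has at least $i-1-4\eta j$ earlier neighbors. So each set contributes at least $(\frac12-O(\eta))j^2$ to the excess, contradicting Lemma \ref{excess}.

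Hence every $y\in W$ has at least $(2-O(\eta))j$ neighbors in the fixed set $Q_x$. Applying (\ref{sparse}) to $W$ gives $|W\setminus Q_x|=O(\eta j)$. Thus $v=|W|=2j+t$ with $t+1\le v/12$.

By Lemma \ref{crit}, $W$ spans at most $j+tv/4$ non-edges, and therefore at least $(j-1)v+tv/4$ edges. Summing over the choices of the non-edges, the expected number of such sets is at most
\[\sum_vn^vp^{(j-1)v}\ell^{3j}(\ell^3p)^{tv/4}\le\sum_v(L\ell^3)^v=o(1).\qedhere\]
\end{proof}

\section{Vanishing Above the Window for Large $p$}\label{large}
Now let $\ell^{-b}\le p\le p_0$. A single edge is no longer unlikely enough to pay for its description, so we work with whole dense subgraphs. Put
\[J=\ell^b,\qquad h=\log_{1/p}J\ge1,\qquad\lambda_0=\ln(1/p_0).\]

\begin{proposition}\label{proplarge}
There is a constant $A_1$ such that a.a.s.\ the rank of $[n]$ is less than $j:=\lceil\kappa+A_1h\rceil$.
\end{proposition}

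Note that $j=O(\ell)$ and $np^j\le J^{-A_1}$. We first fix two constants that do not depend on $A_1$.

There is $\delta\in(0,1)$ such that $\beta=p^\delta$ satisfies
\begin{equation}\label{tail}
P(\mathrm{Bin}(u,p)\ge m)\le p^{0.9m}\qquad\text{whenever }m\ge\beta^3u.
\end{equation}
Indeed, $\binom um\le e^{m\psi(m/u)}$, where $\psi(x)$ is the binary entropy of $x$ (in nats) divided by $x$. The function $\psi$ is decreasing, $\psi(x)\le1+\ln(1/x)$, and $\psi(x)\to0$ as $x\to1$. We need $\psi(\beta^3)\le\lambda/10$. For $\lambda\ge20$ any $\delta\le1/60$ works, and for $\lambda_0\le\lambda\le20$ any small enough $\delta$ works.

We also fix $\epsilon\in(0,1/3)$ such that
\begin{equation}\label{eps}
3x\big(1+\lambda_0^{-1}\ln(e/x^2)\big)\le1/20\qquad\text{for }0<x\le\epsilon.
\end{equation}

\begin{definition}
Let $0\le k\le j$. A set $Q$ of size $v=2k+t$, with $t\ge0$, is \textbf{dense of order $k$} if one of the following holds:
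\begin{itemize}
\item[(I)] $v^2<J$, and $Q$ spans at most $k+3t\min(2t,\epsilon v)$ non-edges;
\item[(II)] every vertex of $Q$ has at least $\max(3k,\beta v)$ neighbors in $Q$.
\end{itemize}
In particular, $\emptyset$ is dense of order $0$.
\end{definition}

\begin{lemma}\label{shrink}
There is $r_2=O(h)$, independent of $A_1$, such that for $k\le j$ every $k$-critical set with at most $J^3$ vertices contains a dense set of order at least $k-r_2$.
\end{lemma}
\begin{proof}
Write $v$ for the size of the current set. Link at a vertex of degree less than $\beta v$, for as long as one exists. This takes at most $3h/\delta+1$ steps. If the result is empty or satisfies (II), we are done.

Otherwise, link at a vertex of minimum degree. This gives a $k_1$-critical set with $v\le3k_1+2$. Now link at a vertex with more than $\epsilon v$ non-neighbors, for as long as one exists. The final set satisfies (I) by Lemma \ref{crit}.

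To bound the length of the last phase, let $c_1$ be an integer with $(1-\epsilon)^{c_1}\le1/5$. If the phase had more than $2c_1$ steps, then $k_1>2c_1$. After $c_1$ steps we would have $2(k_1-c_1)\le(3k_1+2)/5$, which is impossible.
\end{proof}

\begin{lemma}\label{extension}
Fix $k$ and vertex sets $S\subset Q$ with $a=|S|\ge|Q|/10$ and $a\ge1$. The event that $Q$ is dense of order $k$ is contained in an event of probability at most $(p^kJ^{12})^a$ that depends only on the pairs in $Q$ meeting $S$.
\end{lemma}
\begin{proof}
Let $v=|Q|=2k+t$. The number $u$ of such pairs satisfies $a(v-1)/2\le u\le a(v-1)$.

Suppose (II) holds. Summing degrees over $S$ shows that at least $\max(1.5ak,\beta u/2)$ of these pairs are edges, and that at most $a(v-1)(1-\beta)\le2(1-\beta)u$ are non-edges. Since $\max(\beta/2,2\beta-1)\ge\beta^3$, at least $\max(1.5ak,\beta^3u)$ of the pairs are edges. By (\ref{tail}), this has probability at most $p^{ak}$.

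Suppose (I) holds. Put $xv=\min(2t,\epsilon v)$ and $M=3txv$, so that $M\ge x^2v^2$. At most $k+M$ of the pairs are non-edges. By (F4), this has probability at most
\[J^k(e/x^2)^Mp^{u-k-M},\]
where the middle factor is $1$ if $t=0$. We have $J^kp^{-k}\le J^{v}\le J^{10a}$. By (\ref{eps}), $(e/x^2)^Mp^{-M}\le p^{-tv/20}\le p^{-ta/2}$. Finally, $u\ge a(k+t/2-1/2)$. So the probability is at most $(p^kJ^{11})^a$. Take the union of the two events.
\end{proof}

Put
\[r_1=h/\delta+1,\qquad E=r_1+r_2,\qquad E'=E+r_1+1.\]
These are all $O(h)$, so we can choose a constant $A_1\ge25+E'/h$. Then $np^{j-E'}\le J^{-25}$ and $j>E'$.

\begin{lemma}\label{good}
A.a.s.\ no dense set has order at least $j-E'$, and the following hold for all $0\le i\le j$ and all vertex sets $\tau$ of size $j-i$.
\begin{enumerate}
\item There is a set $U_\tau$ of size at most $J$ that contains at least $90\%$ of the vertices of each dense set $Q\subset N(\tau)$ of order at least $i-E'$.
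\item For each $U\subset N(\tau)$ with $|U|\le J$, fewer than $J^2$ vertices of $N(\tau)\setminus U$ have at least $\max(\beta|U|,1.8(i-E'))$ neighbors in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $e^{O(\ell^2)}=e^{o(J)}$ sets $\tau$. Fix one.

For (1), start with $U=\emptyset$. While $|U|\le J$ and some non-empty $Q$ as in (1) has $|Q\setminus U|\ge|Q|/10$, add $Q$ to $U$. Consider a step that adds $a$ vertices. There are at most $J$ choices of the order $k$, at most $n^a$ choices of $Q\setminus U$, and at most $(J+1)^{9a}\le J^{10a}$ choices of $Q\cap U$. The new vertices lie in $N(\tau)$ with probability $p^{(j-i)a}$, and they satisfy the event of Lemma \ref{extension}.

The events for different steps involve disjoint sets of pairs. So in a union bound over all histories, this step contributes a factor of at most
\[\big(np^{j-i}p^{i-E'}J^{23}\big)^a\le J^{-2a}.\]
Summing over the sizes of the steps, $|U|$ exceeds $J$ with probability at most $\sum_{m>J}2^mJ^{-2m}\le e^{-J}$. This proves (1). For $\tau=\emptyset$, the same estimate shows that a.a.s.\ not even one step is made. This proves the first assertion, since a dense set of positive order is non-empty.

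For (2), fix $U$ disjoint from $\tau$. By (\ref{tail}), each vertex outside $U\cup\tau$ qualifies independently, with probability at most $p^{j-i}p^{i-E'}$. By (F4), at least $J^2$ of them qualify with probability at most $(np^{j-E'})^{J^2}\le e^{-J^2}$. There are only $e^{O(J\ell)}$ choices of $\tau$ and $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplarge}]
Assume the conclusions of Lemma \ref{good}. We prove the following by induction on $i\le j$.
\begin{quote}
If $|\tau|=j-i$, then every $W\subset N(\tau)$ of rank at least $i$ contains a dense set of order at least $i-E$.
\end{quote}
For $i=j$ this shows that no set has rank at least $j$, since no dense set has order at least $j-E$. For $i=0$, take the empty set.

Let $i\ge1$, and assume that $W$ is $i$-critical. While some vertex of the current set $W'$ has fewer than $\beta|U_\tau\cap W'|$ neighbors in $U_\tau\cap W'$, link at it. Each step multiplies $|U_\tau\cap W'|$ by less than $\beta$, so we stop after $r\le r_1$ steps. We now have an $(i-r)$-critical set $W'\subset N(\tau\cup\tau')$, where $\tau'$ consists of the $r$ vertices used. Put $U=U_\tau\cap W'$. Every $x\in W'$ has at least $\beta|U|$ neighbors in $U$.

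Let $x\in W'$. The set $W'\cap N(x)$ has rank $i-r-1$ and lies in $N(\tau\cup\tau'\cup x)$. By induction it contains a dense set $Q$ of order at least $i-r-1-E\ge i-E'$. By Lemma \ref{good}(1), at least $0.9|Q|\ge1.8(i-E')$ vertices of $Q$ lie in $U$, and all of them are neighbors of $x$.

Lemma \ref{good}(2) now gives $|W'|\le J+J^2\le J^3$. By Lemma \ref{shrink}, $W'$ contains a dense set of order at least $i-r-r_2\ge i-E$. So the loss $E$ does not accumulate, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}(2)]
Take $A=bA_1$, and let $np^d\le\ell^{-A}$. With $j$ as in Proposition \ref{propsmall} if $p\le\ell^{-b}$, and as in Proposition \ref{proplarge} otherwise, we have $d\ge j-1$. In both cases $[n]$ a.a.s.\ has rank less than $j$ over every field.
\end{proof}

\section{Wedge Summands and Steenrod Operations}\label{steen}
Assume $w\ge10$, and fix $K$ and $j$ as in Theorem \ref{summands}. Let $K$ have $s$ vertices, and put $v=2j+s$ and $L=np^j$. Then
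\[\ell^{0.6}\le L\le\ell^{0.9},\qquad p^{s/2}\ge\ell^{-0.05},\qquad s=O(\ln\ell),\qquad\frac{\ell}{\ln\ell}\le j=O(\ell).\]
Also $j\ln\ell=(1-o(1))w\ell$.

\begin{definition}
Let $O$ be the boundary of the cross-polytope with antipodal pairs $\{x_i,y_i\}$ for $1\le i\le j$, and let $\sigma=\{x_1,\dots,x_j\}$. Let $F$ be the graph of the flag complex $O*K$. An \textbf{exposed copy} is an embedding $\phi$ of $F$ as an induced subgraph of $G(n,p)$ such that no vertex outside the image is adjacent to all of $\phi(\sigma)$.
\end{definition}

\begin{lemma}\label{split}
If $X$ is connected and has $m$ exposed copies, any two of which share at most $j/2$ vertices, then $X\simeq X'\vee\bigvee_m\Sigma^jK$ for some $X'$.
\end{lemma}
\begin{proof}
Let $X'$ consist of the faces that contain none of the $m$ simplices $\phi(\sigma)$. It is connected, since it has the same graph as $X$. The link of $\phi(\sigma)$ is $\phi(K)$, and no copy contains the distinguished simplex of another. So $X$ is obtained from $X'$ by attaching each contractible complex $\phi(\sigma*K)$ along $\phi(\partial\sigma*K)$. The latter lies in $\phi((O\setminus\{\sigma\})*K)\subset X'$, which is contractible. So each attaching map is null-homotopic, and each copy contributes a wedge summand $\Sigma(\partial\sigma*K)\simeq\Sigma^jK$.
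\end{proof}

\begin{proof}[Proof of Theorem \ref{summands}]
We use the second moment method. Let $Z$ be the number of exposed copies. For injections $\phi,\psi\colon V(F)\to[n]$, let $\mathcal R$ be the probability that both are exposed copies, divided by the product of the two probabilities. Then $\E Z^2/(\E Z)^2$ is the mean of $\mathcal R$ for fixed $\phi$ and uniformly random $\psi$.

Suppose the images share $t$ vertices. Then $\mathcal R=0$ unless $\phi^{-1}\psi$ is an isomorphism between induced subgraphs of $F$. In that case, let $m$ be the number of non-edges of these subgraphs, and let $a=|\phi(\sigma)\cap\psi(\sigma)|\le\min(t,j)$. A vertex outside both images is a common neighbor of neither simplex with probability $1-2p^j+p^{2j-a}$. Therefore
\[\mathcal R\le p^{-t^2/2}(1-p)^{-m}\exp\big(4vp^j+2Lp^{j-a}\big).\]
We split the mean according to $t$.
\begin{itemize}
\item For $t=0$, we have $\mathcal R\le1+n^{-1+o(1)}$.
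\item For $1\le t\le j/2$, the overlap has probability at most $(2v^2/n)^t$. We have $p^{-t/2}\le n^{1/4}$ and $m\le st$, and the exponential factor is $1+o(1)$. The total contribution is at most $2\sum_{t\ge1}n^{(-3/4+o(1))t}\le n^{-1/2}$.
\item For $t>j/2$, there are at most $4^v$ choices of the domain and range of $\phi^{-1}\psi$. The isomorphism is then determined by the images of one vertex from each antipodal pair inside the domain, of the at most $v-t$ vertices whose antipode is outside it, and of the vertices of $K$. So there are at most $4^vv^{t/2+(v-t)+s}$ possibilities, each of probability at most $(2/n)^t$.

Now $p^{-t^2/2}=p^{-tv/2}p^{t(v-t)/2}$ and $vp^{t/2}\le1$. Also $m\le j+s^2$, and $L+s^2+s\ln v=o(j)$. So the contribution of $t$ is at most
\[e^{O(j)}\Big(\frac{\sqrt v}{np^{v/2}}\Big)^t=e^{O(j)}\Big(\frac{\sqrt v}{Lp^{s/2}}\Big)^t\le e^{O(j)}\ell^{-j/40}.\]
The sum over these $t$ is at most $\gamma:=n^{-w/50}\le n^{-1/5}$.
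\end{itemize}
By Chebyshev's inequality, $Z\ge\E Z/2$ except with probability $O(n^{-1/5})$. Let $Z'$ count the ordered pairs of exposed copies, equal or not, that share more than $j/2$ vertices. The last case shows $\E Z'\le\gamma(\E Z)^2$, so $Z'\le\gamma^{1/2}(\E Z)^2$ except with probability $n^{-1/10}$.

By Tur\'an's theorem there are at least $Z^2/Z'\ge n^{w/200}$ exposed copies, any two of which share at most $j/2$ vertices. There are only $n^{o(1)}$ choices of $K$ and $j$, so a.a.s.\ this holds for all of them. Since $X$ is a.a.s.\ connected, Lemma \ref{split} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
By Theorem \ref{window} and universal coefficients, the reduced cohomology of $X$ over any field lies in the window, and the homology group in the top degree of the window is free. In particular,
\begin{equation}\label{ops}
\text{every Steenrod operation of degree at least $1+(A+6)w$ acts trivially.}
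\end{equation}

(1) The window contains only the integer $\lfloor\kappa\rfloor$, and $np^3\ge\ell^6$. Apply (F2) and (F3).

(2) The upper bounds follow from Theorem \ref{window} and (\ref{ops}). For the lower bounds we apply Theorem \ref{summands}, which offers at least $w/5$ values of $j$, to two families of complexes.

Write $m=\sum_{i\in I}2^i$, and let $k=\max I$. The presentation complex of
\[\Big\langle a_0,\dots,a_k\ \Big|\ a_i^2a_{i+1}^{-1}\ (i<k),\ \prod_{i\in I}a_i\Big\rangle\]
has $H_1=\Z/m$ and a triangulation with $O(\log m)$ faces. Its barycentric subdivision is a flag complex with $O(\log m)$ vertices. This gives the torsion, which a wedge of spheres does not have.

The join of $i$ copies of a fixed flag triangulation of $\mathbb RP^2$ is flag and has $O(i)$ vertices. It is homotopy equivalent to an iterated suspension of the smash power $(\mathbb RP^2)^{\wedge i}$. There the Cartan formula gives $Sq^i(u_1\cdots u_i)=u_1^2\cdots u_i^2\ne0$, where $u_1,\dots,u_i$ are the generators of degree one. Since $Sq^i$ is stable, it acts non-trivially on $X$.

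(3) Theorem \ref{summands}, applied to a barycentric subdivision, shows that (a) implies (b). Each non-zero Steenrod operation acts non-trivially on some finite complex, namely a skeleton of an Eilenberg--MacLane space (see \cite[Section 5]{Kog24}). So (b) implies (c). If $w$ is bounded along a subsequence, then by (\ref{ops}) some fixed $Sq^i$ a.a.s.\ acts trivially along it. So (c) implies (a).

(4) Here $\kappa\ge4$ and $w=o(\kappa)$. So the first and last integers $a,a'$ of the window satisfy $a\ge2$ and $a'\le2a-1$. Apply (F2) and (F3).
\end{proof}

\section{Concluding Remarks and Open Problems}\label{open}
\begin{itemize}
\item We have found the order of the number of non-zero homology groups, but not its leading constant. For constant $p$, the smallest maximal cliques occur near $np^d=\ell^2$, and the largest induced cross-polytopes near $np^d=\ell^{1/2}$. This suggests that the number is $(\frac32+o(1))w$. We have not proved this.
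\item Theorem \ref{phase} leaves a bounded range of $w$ in which the wedge of spheres property is lost. It also does not say whether $X$ is a wedge of spheres when $w$ is small and $\kappa$ is within $Aw$ of an integer.
\item The constants depend on $p_0$. The case $p\to1$, which concerns independence complexes of sparse random graphs, is not covered. Neither are lower models in which some $p_i$ with $i\ge2$ is less than $1$.
\end{itemize}

\end{document}
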